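\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,hyperref}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\SSS}{\mathcal S}
\newcommand{\ba}{\mathbf a}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{example}[theorem]{\bf Example}

\begin{document}

\title{A cube-root bound for Paley graphs over fields of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Lov\'asz's theta number bounds the clique number of the Paley graph of order $q=p^n$ by $\sqrt q$. We prove the bound $q^{1/3+o(1)}$ as $n\to\infty$ through odd values, uniformly in $p$. More generally, in fields of large degree any two sets of size $q^{1/3+\eps}$ whose mutual differences are nonzero squares lie, up to $\log_2q$ points each, on a common M\"obius image of $\F_{\sqrt q}$. In this statement the exponent $1/3$ is optimal. As an application, every fixed level of the block-diagonal semidefinite programming hierarchy has integrality gap at least $q^{1/6-o(1)}$ on these Paley graphs of nonsquare order.
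\end{abstract}

\maketitle

\section{Introduction}

Upper bounds for the stability number $\alpha(G)$ of a graph are commonly obtained from the theta number \cite{Lo79} and from the semidefinite hierarchies which refine it \cite{LS91,Las01}. Gvozdenovi\'c, Laurent and Vallentin \cite{GLV} introduced a block-diagonal hierarchy and tested it on Paley graphs. For a prime power $q=p^n\equiv1\pmod 4$, the Paley graph $P_q$ has vertex set $\F_q$, and its edges are the pairs whose difference is a nonzero square. It is self-complementary, so its clique number equals $\alpha(P_q)$, and
\begin{equation*}
\alpha(P_q)\le\vartheta(P_q)=\sqrt q.
\end{equation*}
Behind the experiments in \cite{GLV}, and later ones in \cite{KM,KY}, are two questions: how far below $\sqrt q$ the stability number lies, and how close to it a fixed level of the hierarchy comes.

The answers depend on the field. If $q$ is a square, then the subfield $\F_{\sqrt q}$ is a clique, and Blokhuis \cite{Bl84} showed that all cliques of this size are affine images of it. For primes, Hanson and Petridis \cite{HP} obtained the bound $\sqrt{p/2}+1$, and Cochrane \cite{Co26} recently broke the square-root barrier with the bound $O(p^{2/5})$. His proof uses derivatives of order about $p^{3/5}$ and needs this order to be smaller than the characteristic. For the other nonsquare orders, the best published bounds we know of are due to Yip \cite{Yip}, and they improve on $\sqrt q$ by a constant factor at most.

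In this paper we treat all fields of large degree, which includes all large fields of any fixed odd characteristic. We show that
\begin{equation*}
\alpha(P_q)\le q^{1/3+o(1)}\qquad(q=p^n,\ n\text{ odd},\ n\to\infty),
\end{equation*}
uniformly in $p$. For even $n$ we show that every clique of size $q^{1/3+\eps}$ comes from the subfield, apart from $O(\log q)$ vertices. Both facts follow from one theorem on complete bipartite subgraphs (Theorem~\ref{thm:main}), for which the exponent $1/3$ cannot be lowered. We do not claim that $1/3$ is the true exponent for cliques. The theorem gives nothing for small $n$, in particular for prime fields.

The proof writes the quadratic character of $b-a$ as a product of $n$ factors, one for each Frobenius conjugate, and divides these factors into three groups of about equal size. The first group becomes harmless after multiplication by polynomials of low degree in $a$. The second group yields a matrix of large rank, and the third is too short to cancel it. The idea of taking products over several points of one side and multiplying by low-degree monomials is due to Cochrane \cite{Co26}; our rank comparison also resembles the method of shifted partial derivatives \cite{Ka}. Low-degree equations for a power of Frobenius occur as an obstruction in \cite{CCS}. The new ingredients are a rank bound valid in every odd characteristic, and a Jacobian argument which shows that, among all such equations, only those coming from a subfield matter.

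\subsection*{Contents of the paper}

In Section~\ref{sec:main} we state and prove the main theorem. In Section~\ref{sec:sdp} we derive the integrality gap for the block-diagonal hierarchy, and in Section~\ref{sec:ex} we give examples which show that the theorem is sharp.

\subsection*{Notation}

Throughout, $p$ is an odd prime, $q=p^n$, and $K$ is an algebraic closure of $\F_q$. For $a\in\F_q$ and $j\in\Z/n\Z$ we set $a^{[j]}:=a^{p^j}$, and $\|j\|$ is the distance from $j$ to $n\Z$. Intervals $[j,j')$ consist of integers. The Hasse derivative $D^Jf$ is the coefficient of $t^J$ in $f(x+t)$, so that
\begin{equation*}
D^J(fg)=\sum_{I+I'=J}D^If\,D^{I'}g,\qquad D^ID^J=\binom{I+J}{J}D^{I+J}.
\end{equation*}
For a divisor $E$ on a curve, $\LL(E)$ is its Riemann--Roch space, and $(f)_\infty$ is the pole divisor of $f$. If $q=r^2$ we write $\bar z:=z^r$. A {\em circle} is then a set
\begin{equation*}
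\{z\in\F_q\mid \alpha z\bar z+\beta z+\bar\beta\bar z+\gamma=0\},\qquad\alpha,\gamma\in\F_r,\quad\beta\in\F_q,\quad\alpha\gamma\ne\beta\bar\beta.
\end{equation*}
These are the finite parts of the M\"obius images of $\F_r\cup\{\infty\}$; they include the lines.

\section{Large bicliques}
\label{sec:main}

We call a pair of sets $A,B\subseteq\F_q$ a {\em biclique} if $b-a$ is a nonzero square for all $a\in A$, $b\in B$.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is an $n_0$ such that the following holds for all odd primes $p$ and all $n\ge n_0$. If $A,B$ is a biclique in $\F_q$ with $|A|,|B|\ge q^{1/3+\eps}$, then $n$ is even, and there is a circle which contains all but at most $\log_2q$ elements of $A$ and all but at most $\log_2q$ elements of $B$.
\end{theorem}

Splitting a clique into two halves and using $\eps/2$ gives the following.

\begin{corollary}\label{cor:clique}
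Let $\eps>0$, let $n$ be sufficiently large in terms of $\eps$, and let $q\equiv1\pmod4$. If $n$ is odd, then $\alpha(P_q)<q^{1/3+\eps}$. If $n$ is even, then every clique of $P_q$ of size at least $q^{1/3+\eps}$ has all but at most $2\log_2q$ of its vertices on one circle.
\end{corollary}

In Section~\ref{sec:rank} we prove the rank bound. Its hypothesis excludes certain equations between the conjugates of the points of $A$, and in Section~\ref{sec:arcs} we collect the equations that do occur. In Section~\ref{sec:mono} we study the remaining conjugates on $B$. The ranks are compared in Section~\ref{sec:compare}, which produces a curve of small degree through many points of $B$. In Section~\ref{sec:circle} we show that this curve is a circle.

\subsection{A rank bound}
\label{sec:rank}

Let $A\subseteq K$ be finite and let $\zeta_1,\ldots,\zeta_s:A\to K$ be injective maps. Let $Q\ge p$ be a power of $p$ and set $d:=(Q+1)/2$. For $\ba=(a_1,\ldots,a_k)\in A^k$ and $0\le i\le s$ define
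\begin{equation*}
u_{i,k}(x;\ba):=\prod_{h=1}^i\prod_{\nu=1}^k\big(x_h-\zeta_h(a_\nu)\big)^d\in K[x_1,\ldots,x_i].
\end{equation*}
Its coefficients are functions on $A^k$. Let $\CC_{k,e}$ be the space of polynomials in $z_1,\ldots,z_k$ of degree at most $e$ in each variable. Let $\SSS_{k,e}\subseteq K^{A^k}$ be the span of the functions $c(\ba)\gamma(\ba)$, where $c\in\CC_{k,e}$ and $\gamma$ is a coefficient of $u_{s,k}$.

\begin{proposition}\label{prop:rank}
Let $k:=2^{s+1}-2$ and $e\ge0$. Assume that for each $h$, no nonzero $G\in K[Z,W]$ with $\deg_ZG<2^s(e+1)$ and $\deg_WG\le2^kQ^2$ satisfies $G(a,\zeta_h(a))=0$ for all $a\in A$. Then $\dim\SSS_{k,e}\ge(e+1)^kQ^s$.
\end{proposition}

\begin{proof}
Set $\KK_i:=K(x_1,\ldots,x_i)$. A {\em relation of type} $(i,\kappa,f)$ is a family $c_J\in\KK_i\otimes\CC_{\kappa,f}$, indexed by the box $\{0,\ldots,Q-1\}^i$, such that
\begin{equation*}
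\sum_Jc_J(\ba)\,D^Ju_{i,\kappa}(x;\ba)=0\qquad(\ba\in A^\kappa).
\end{equation*}
We order multi-indices lexicographically, with the last coordinate most significant. The {\em leading index} of a nonzero relation is the largest $J$ with $c_J\ne0$. Set $k_i:=2^{i+1}-2$ and $e_i:=2^{s-i}(e+1)-1$. We show by induction that there is no nonzero relation of type $(i,k_i,e_i)$. For $i=s$ this gives $(e+1)^kQ^s$ independent vectors in $\KK_s\otimes\SSS_{k,e}$, as required.

The case $i=0$ is trivial. Let $i\ge1$, and set $\kappa:=k_{i-1}+1$, $\delta:=(Q-1)/2=d-1$ and $H:=2^kQ^2$. Note that $k_i=2\kappa$ and $e_{i-1}=2e_i+1$. We write $J=(J',j)$. Let $\RR_\ell$ be the $\KK_i$-space of relations of type $(i,\kappa,2e_i)$ with $c_{(J',j)}=0$ for $j>\ell$.

\smallskip
{\em Step 1: A relation in $\RR_\delta$ whose coefficients are polynomials in $x_i$ of degree at most $H$ over $\KK_{i-1}$ lies in $\RR_{\delta-1}$.}
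Fix $a_1=a$ and take $a_2,\ldots,a_\kappa\ne a$. By injectivity, $u_{i,\kappa}$ vanishes to order exactly $d$ along $x_i=\zeta_i(a)$. Hence its $j$-th derivative in $x_i$ vanishes there to order at least $2$ for $j<\delta$. For $j=\delta$ the order is exactly $1$, because $\binom d{d-1}=d\ne0$ in $K$. Divide the relation by $x_i-\zeta_i(a)$ and substitute $x_i=\zeta_i(a)$. This gives
\begin{equation*}
\sum_{J'}c_{(J',\delta)}(a,a_2,\ldots,a_\kappa)\big|_{x_i=\zeta_i(a)}\;D^{J'}\big(\phi_a\,u_{i-1,\kappa-1}(x;a_2,\ldots,a_\kappa)\big)=0,
\end{equation*}
where $\phi_a:=\prod_{h<i}(x_h-\zeta_h(a))^d\ne0$. After multiplication by $\prod_{\nu\ge2}(a_\nu-a)$ this holds on all of $A^{\kappa-1}$, and the product rule turns it into a relation of type $(i-1,k_{i-1},e_{i-1})$. That relation is zero by induction. By considering the largest $J'$ with a nonzero coefficient, we see that every $c_{(J',\delta)}$ vanishes identically in $z_2,\ldots,z_\kappa$ at $(z_1,x_i)=(a,\zeta_i(a))$. This holds for all $a\in A$. Expand $c_{(J',\delta)}$ in a $K$-basis of $\KK_{i-1}[z_2,\ldots,z_\kappa]$. Each coefficient is a polynomial in $(z_1,x_i)$ to which the hypothesis applies. So $c_{(J',\delta)}=0$.

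\smallskip
{\em Step 2: Few indices $(J',\delta)$ are leading.}
Set $N:=Q^{i-1}(2e_i+1)^\kappa$. The space $\RR_\delta$ is cut out by $dN-\dim\RR_\delta$ linear equations in $dN$ unknowns, whose entries are polynomials in $x_i$ of degree at most $\kappa d$. Hence its polynomial solutions of degree at most $H$ form a $\KK_{i-1}$-space of dimension at least
\begin{equation*}
(H+1)dN-(H+1+\kappa d)(dN-\dim\RR_\delta)\ge(H+1)\dim\RR_\delta-\kappa d^2N.
\end{equation*}
By Step~1 these solutions lie in $\RR_{\delta-1}$. An element of $\RR_{\delta-1}$ is determined by a fixed set of $\dim\RR_{\delta-1}$ coordinates, so this dimension is at most $(H+1)\dim\RR_{\delta-1}$. As $2^{\kappa+1}\kappa\le4^\kappa\le2^k$, we get
\begin{equation*}
\dim\RR_\delta/\RR_{\delta-1}\le\frac{\kappa d^2N}{H+1}<2^{-\kappa-1}N.
\end{equation*}
Call $J$ {\em leading} if it is the leading index of a relation of type $(i,\kappa,e_i)$. Choose one such relation for each leading index $(J',\delta)$ and multiply it by the $(e_i+1)^\kappa$ monomials of $\CC_{\kappa,e_i}$. All these relations are independent modulo $\RR_{\delta-1}$. So fewer than half of the $Q^{i-1}$ indices $(J',\delta)$ are leading. Set $\Omega:=(Q-1,\ldots,Q-1)$. Since $J\mapsto\Omega-J$ permutes the indices $(J',\delta)$, there are two indices $J_1,J_2$, neither of them leading, with $J_1+J_2=\Omega$.

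\smallskip
{\em Step 3: Every relation of type $(i,2\kappa,e_i)$ has $c_\Omega=0$.}
Let $\varphi_1,\varphi_2$ be linear forms on $\KK_i\otimes\CC_{\kappa,e_i}$. As $J_\mu$ is not leading, linear duality gives $\lambda_\mu:A^\kappa\to\KK_i$ such that, for all $c$,
\begin{equation*}
\sum_{\ba}\lambda_\mu(\ba)\,c(\ba)\,D^Iu_{i,\kappa}(x;\ba)=
\begin{cases}0&\text{if $I$ is in the box and precedes $J_\mu$},\\ \varphi_\mu(c)&\text{if }I=J_\mu.\end{cases}
\end{equation*}
We have $u_{i,2\kappa}(x;\ba,\ba')=u_{i,\kappa}(x;\ba)u_{i,\kappa}(x;\ba')$. Apply $\lambda_1\otimes\lambda_2$ to the relation and expand by the product rule. A term $D^{I_1}u\,D^{I_2}u$ survives only if $I_\mu$ does not precede $J_\mu$ for $\mu=1,2$. Since $I_1+I_2$ lies in the box, this forces $I_\mu=J_\mu$. Thus $(\varphi_1\otimes\varphi_2)(c_\Omega)=0$ for all $\varphi_1,\varphi_2$, and $c_\Omega=0$.

\smallskip
Finally, suppose that a nonzero relation of type $(i,2\kappa,e_i)$ has leading index $J$, and apply $D^{\Omega-J}$ to it. No derivative outside the box appears, because $\binom{j+j'}{j}\equiv0\pmod p$ whenever $j,j'<Q\le j+j'$. Only indices which are at least $J$ in every coordinate contribute to $\Omega$. So the new relation has the coefficient $\binom\Omega Jc_J=\pm c_J\ne0$ at $\Omega$, contrary to Step~3.
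\end{proof}

\subsection{Equations between conjugates}
\label{sec:arcs}

From now on we assume that Theorem~\ref{thm:main} fails for some $\eps>0$. Then there is a sequence of counterexamples with $n\to\infty$, in which $p$ may vary. All objects below depend on the term of this sequence, and $o(1)$ refers to the sequence. We pass to subsequences freely and discard finitely many terms without mention.

We write $x\approx y$ if $\log(x/y)=o(\log q)$. Note that $p\approx1$. A set is {\em large} if it has at least $q^{1/3+\eps-o(1)}$ elements. Two indices $j,j'$ are {\em far apart} if $\liminf\|j-j'\|/n>0$.

An {\em equation} on a set $A'\subseteq A$ is a pair $(j,G)$, where $G\in K[Z,W]$ is irreducible,
\begin{equation*}
\partial_ZG\ne0,\qquad\deg_ZG\le q^{1/3},\qquad\deg_WG\approx1,\qquad G(a,a^{[j]})=0\quad(a\in A').
\end{equation*}

\begin{lemma}\label{lem:curve}
Let $m$ be fixed and let $(j_1,G_1),\ldots,(j_m,G_m)$ be equations on a large set $A'$. There are a smooth irreducible projective curve $X$ over $K$, functions $y_1,\ldots,y_m$ on $X$, and a large set $A''\subseteq A'$, identified with a set of points of $X$, such that:
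\begin{enumerate}
\item[(a)] $y_i(a)=a^{[j_i]}$ for $a\in A''$, and $\deg y_i\approx\deg_ZG_i$.
\item[(b)] Let $0\le s<n$ with $s\equiv j_l-j_i\pmod n$. If $p^s\deg y_i<|A''|/2$ along a subsequence, then along it $s=o(n)$ and $\deg y_i\approx\deg y_l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Remove from the $Z$-line the at most $mq^{1/3}$ zeros of the leading coefficients of the $G_i$ with respect to $W$. Over what remains, the equations $G_i(Z,W_i)=0$ define a finite flat scheme of degree $D:=\prod_i\deg_WG_i\approx1$. It has at most $D$ components, each dominating the line. One of them contains the points $(a,a^{[j_1]},\ldots,a^{[j_m]})$ for a large set $A''$. Let $X$ be its smooth projective model, lift these points to $X$, and let $z,y_1,\ldots,y_m$ be the coordinate functions.

The degree $\nu_i:=[K(X):K(z,y_i)]$ is at most $D$, and $\deg y_i=\nu_i\deg_ZG_i$. This gives (a). Since $\partial_ZG_i\ne0$, the inseparable degree of $y_i$ is at most $\nu_i$. In (b), the function $y_l-y_i^{p^s}$ has more zeros than poles, so it vanishes. Then $p^s\le\nu_l\le D$, and (b) follows.
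\end{proof}

Consider, along all subsequences, the families of equations on a large subset of $A$ which begin with $(0,Z-W)$ and whose indices are pairwise far apart. By Lemma~\ref{lem:curve}(b), distinct indices in such a family have cyclic distance at least $(\eps-o(1))n$. So the family has at most $1/\eps$ members. We fix a family with the largest possible number $m$ of members, ordered so that $0=j_1<\cdots<j_m<j_{m+1}:=n$. We take $X$, the $y_i$ and the large set from Lemma~\ref{lem:curve}, and we now call this set $A'$.

Let $g_i>j_i$ be the least integer such that $R_i:=p^{g_i-j_i}$ satisfies $R_i\deg y_i\ge q^{1/3}$. Set
\begin{equation*}
w_i:=y_i^{R_i},\qquad Q_i:=p^{j_{i+1}-g_i},\qquad E:=\sum_{i=1}^m(w_i)_\infty.
\end{equation*}
We call $[j_i,g_i)$ an {\em arc} and $[g_i,j_{i+1})$ a {\em gap}. We have $w_i(a)=a^{[g_i]}$ on $A'$, and
\begin{equation}\label{eq:sizes}
\deg w_i\approx q^{1/3},\qquad Q_i\ge q^{\eps-o(1)},\qquad\prod_{i=1}^mQ_i\le q^{2/3+o(1)}.
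\end{equation}
The second estimate follows from Lemma~\ref{lem:curve}(b), and is trivial for $m=1$. The third holds because $\deg y_1\approx1$, so that $R_1\approx q^{1/3}$. The next lemma says that the interiors of the gaps carry no equations.

\begin{lemma}\label{lem:free}
For every $\theta>0$ there is an $\eta>0$ such that the following holds for all but finitely many terms. If $g_i+\theta n\le j\le j_{i+1}-\theta n$ for some $i$, then no nonzero $G$ with $\deg_ZG\le q^{1/3}$ and $\deg_WG\le q^\eta$ satisfies $G(a,a^{[j]})=0$ on $A'$.
\end{lemma}

\begin{proof}
Otherwise, along a diagonal subsequence, there are such $j$ and $G$ with $\deg_WG\le q^{o(1)}$. The factors of $G$ which do not involve $W$ account for at most $q^{1/3}$ points of $A'$, and there are at most $q^{o(1)}$ other irreducible factors. So one of the latter vanishes on a large subset of $A'$. It involves $Z$, because $a\mapsto a^{[j]}$ is injective. Write it as $G_0(Z^{p^v},W)$ with $\partial_ZG_0\ne0$. Taking $p^v$-th roots of the coefficients of $G_0$ gives an equation $(j-v,G')$ on this subset, with $p^v\deg_ZG'\le q^{1/3}$.

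By the maximality of $m$, we have $\|j-v-j_l\|=o(n)$ for some $l$, along a subsequence. Lemma~\ref{lem:curve}, applied to the enlarged family, then gives $\deg_ZG'\approx\deg_ZG_l$. Hence $p^v\le q^{o(1)}R_l$. So $j$ is within cyclic distance $o(n)$ of the arc $[j_l,g_l)$, a contradiction.
\end{proof}

\subsection{Independent monomials on $B$}
\label{sec:mono}

The biclique property is used through the following identity. For $a\in A$ and $b\in B$ we have
\begin{equation*}
\prod_{l=0}^{n-1}(b^{[l]}-a^{[l]})^{(p-1)/2}=(b-a)^{(q-1)/2}=1.
\end{equation*}
The partial product over an interval $[t,t')$ equals $(b^{[t]}-a^{[t]})^{(p^{t'-t}-1)/2}$, and its square is $(b^{[t']}-a^{[t']})/(b^{[t]}-a^{[t]})$. Hence, if $S\subseteq[0,n)$ is a disjoint union of intervals $[t_h,t'_h)$,
\begin{equation}\label{eq:split}
\prod_h(b^{[t_h]}-a^{[t_h]})^{(p^{t'_h-t_h}+1)/2}
=\prod_h(b^{[t'_h]}-a^{[t'_h]})\prod_{l\notin S}(b^{[l]}-a^{[l]})^{(p-1)/2}.
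\end{equation}

We say that $B$ is {\em special} if, along some subsequence, there are a large set $B'\subseteq B$, an index $j$ far from $0$, and an irreducible $G\in K[Z,W]$ of total degree $\approx1$, such that $G(b,b^{[j]})=0$ for all $b\in B'$.

\begin{lemma}\label{lem:mono}
If $B$ is not special, then there are integers $1\le N_i\le Q_i$ with $\prod_iN_i\ge q^{1/3+\eps-o(1)}$ such that the monomials $\prod_i(b^{[g_i]})^{f_i}$, $0\le f_i<N_i$, are linearly independent as functions of $b\in B$.
\end{lemma}

\begin{proof}
For $b\in B$ set $x_b:=(b^{[g_1]},\ldots,b^{[g_m]})\in K^m$. Define a polynomial map $F:K^m\to K^{A'}$ and functions $h_b$ on $X$ by
\begin{equation*}
F(x)(a):=\prod_i(x_i-w_i(a))^{(Q_i+1)/2},\qquad h_b:=\prod_i(b^{[j_i]}-y_i)^{(R_i+1)/2}\in\LL(E).
\end{equation*}
Identity \eqref{eq:split}, with $S$ the union of the gaps, says that $F(x_b)=h_b|_{A'}$. So the class $\bar F$ of $F$ modulo $\LL(E)|_{A'}$ vanishes at every $x_b$.

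Discard the at most $m\deg E\approx q^{1/3}$ elements $b$ for which some $w_i-b^{[g_i]}$ vanishes at a point of $E$. Call a remaining $b$ {\em regular} if the differential of $\bar F$ at $x_b$ is injective. We first show that at least half of the remaining elements are regular.

Let $b$ be irregular, and let $c\ne0$ be in the kernel of the differential. As $(Q_i+1)/2=1/2$ in $K$, the function
\begin{equation*}
\psi:=h_b\sum_l\frac{c_l}{b^{[g_l]}-w_l}
\end{equation*}
agrees on $A'$ with an element of $\LL(E)$. Their difference has at most $2\deg E<|A'|$ poles, so $\psi\in\LL(E)$. Fix $i$ with $c_i\ne0$. For a zero $\xi$ of $b^{[g_i]}-w_i$ set $\mu_l(\xi):=\ord_\xi(b^{[g_l]}-w_l)\ge0$. Since $b^{[g_l]}-w_l=(b^{[j_l]}-y_l)^{R_l}$ and $R_l\ge3$, we have $\ord_\xi h_b\le\frac23\sum_l\mu_l(\xi)$. If $\mu_l(\xi)<\mu_i(\xi)/2m$ for all $l\ne i$, then the sum in $\psi$ has a pole of order $\mu_i(\xi)>\ord_\xi h_b$. This is impossible, as $\xi$ is not a point of $E$. Summing over $\xi$, we find an $l\ne i$ with
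\begin{equation}\label{eq:overlap}
\sum_\xi\min\{\mu_i(\xi),\mu_l(\xi)\}\ge\frac{\deg w_i}{2m^2}.
\end{equation}
Let $C$ be the plane curve parametrized by $(w_i,w_l)$, and let $\nu$ be the degree of $X\to C$. The left side of \eqref{eq:overlap} is $\nu$ times the multiplicity of $C$ at $(b^{[g_i]},b^{[g_l]})$. Moreover $\nu\deg C\le\deg w_i+\deg w_l$. By \eqref{eq:sizes} this multiplicity is therefore at least $(\deg C)/T$, where $T\approx1$ does not depend on $b$.

If more than half of the remaining elements were irregular along a subsequence, one pair $(i,l)$ would serve a large set $B'$. The multiplicities $\mu$ of an irreducible plane curve satisfy $\sum\mu(\mu-1)\le(\deg C)^2$. So $\deg C\ge2T$ would give $|B'|\le2T^2$, which is false. Thus $\deg C\approx1$, and $C$ contains $(b^{[g_i]},b^{[g_l]})$ for all $b\in B'$. The indices $g_i,g_l$ are far apart by \eqref{eq:sizes}. Taking $p^{g_i}$-th roots shows that $B$ is special, contrary to the assumption.

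So the set $B_1$ of regular elements is large. Composing $\bar F$ with $m$ generic linear forms gives polynomials $F_1,\ldots,F_m$, of degree at most $Q_h$ in $x_h$, which vanish with nonzero Jacobian at each $x_b$, $b\in B_1$. Write $F_i=\sum_lF^b_{il}(x)(x_l-b^{[g_l]})$ with the same degree bounds. The classical determinant $\det(F^b_{il})$ equals the Jacobian at $x_b$. It vanishes at every other $x_{b'}$, where the matrix annihilates $x_{b'}-x_b$. Give $x_h$ the weight $1/Q_h$. These determinants show that polynomials of weight at most $m^2$ realize all functions on $\{x_b\mid b\in B_1\}$.

Take the standard monomials of the ideal of this set, for a monomial order refining the weight. There are $|B_1|$ of them, they are independent on the set, they are closed under division, and they have weight at most $m^2$. Sort them by the dyadic ranges $2^{t_h}\le f_h+1<2^{t_h+1}$ of their exponents $f_h$. There are $q^{o(1)}$ classes, so some nonempty class has $\prod_h2^{t_h}\ge q^{-o(1)}|B_1|$. All monomials with $f_h<2^{t_h}$ for every $h$ are then standard, and $2^{t_h}\le m^2Q_h+1$. Take $N_h:=\min\{2^{t_h},Q_h\}$.
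\end{proof}

\subsection{Comparing the ranks}
\label{sec:compare}

\begin{proposition}\label{prop:special}
The set $B$ is special.
\end{proposition}

\begin{proof}
Suppose not, and take the $N_i$ from Lemma~\ref{lem:mono}. Set $\theta:=\eps/6m$, take $\eta\le\theta$ from Lemma~\ref{lem:free}, and set $c:=\lfloor\eta n/3\rfloor$. In each range
\begin{equation*}
g_i+\theta n\le j\le g_i+\log_pN_i-\theta n
\end{equation*}
place as many disjoint intervals of $c$ integers as possible. Let $t_1,\ldots,t_s$ be the first elements of all these intervals. As $s\le4/\eta$, we may assume that $s$ is constant. Set
\begin{equation*}
k:=2^{s+1}-2,\qquad Q:=p^{c-k},\qquad d:=(Q+1)/2,\qquad e:=\lfloor2^{-s}q^{1/3}\rfloor-1.
\end{equation*}
In each gap at most $3\theta n+O(1)$ of the first $\log_pN_i$ indices are unused, so
\begin{equation}\label{eq:Qs}
Q^s\ge q^{1/3+\eps/2-o(1)}.
\end{equation}
Since $2^kQ^2\le q^\eta$, Lemma~\ref{lem:free} allows us to apply Proposition~\ref{prop:rank} to $A'$ and the maps $\zeta_h(a):=a^{[t_h]}$. It gives $\dim\SSS_{k,e}\ge q^{k/3-o(1)}Q^s$.

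We now bound this dimension from above. The polynomial $u_{s,k}$ has degree $kd<p^c$ in each variable. The substitution $x_h=b^{[t_h]}$ therefore sends its monomials to distinct monomials from Lemma~\ref{lem:mono}, which are independent on $B$. Hence the coefficients of $u_{s,k}$ span the same space as the functions
\begin{equation*}
U_b(\ba):=\prod_{\nu=1}^k\prod_{h=1}^s(b^{[t_h]}-a_\nu^{[t_h]})^d\qquad(b\in B).
\end{equation*}
Apply \eqref{eq:split} with $t'_h=t_h+c-k$ to each $a_\nu$. On the right side, the arcs contribute the value at $a_\nu$ of $\prod_i(b^{[j_i]}-y_i)^{(R_i-1)/2}\in\LL(E)$. What remains consists of the $s$ linear factors and of one factor $(b^{[t]}-a_\nu^{[t]})^{(p^{t'-t}-1)/2}$ for each of the at most $s+m$ intervals $[t,t')$ left over in the gaps. Expand the product of these remaining factors over all $\nu$ in powers of the conjugates of $b$. It lies in a space $\mathcal M$ of functions on $(A')^k$, independent of $b$, with
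\begin{equation*}
\dim\mathcal M\le(k+1)^{2s+m}\,Q^{-s}\prod_iQ_i\le q^{2/3+o(1)}Q^{-s}.
\end{equation*}
Thus $U_b\in\LL(E)^{\otimes k}\cdot\mathcal M$. As $y_1(a)=a$ on $A'$, we get
\begin{equation*}
\SSS_{k,e}\subseteq\LL\big(E+e(y_1)_\infty\big)^{\otimes k}\cdot\mathcal M.
\end{equation*}
The divisor here has degree $\approx q^{1/3}$ and $k$ is constant, so $\dim\SSS_{k,e}\le q^{k/3+2/3+o(1)}Q^{-s}$. Together with the lower bound this gives $Q^s\le q^{1/3+o(1)}$, contradicting \eqref{eq:Qs}.
\end{proof}

\subsection{From curves to circles}
\label{sec:circle}

Let $B'$, $j$ and $G$ be as in the definition of a special set. Being irreducible, $G$ involves both variables. If $G=G_0(Z^p,W)$, we take $p$-th roots of the coefficients of $G_0$ and replace $j$ by $j-1$. If $G=G_0(Z,W^p)$, we replace $G$ by $G_0$ and $j$ by $j+1$. After $o(n)$ such steps both partial derivatives of $G$ are nonzero, and $j$ is still far from $0$. Set $D:=\deg G\approx1$, let $C$ be the curve $G=0$, and let $z,w$ be its coordinate functions.

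\begin{lemma}\label{lem:half}
The degree $n$ is even and $j\equiv n/2\pmod n$.
\end{lemma}

\begin{proof}
Applying a power of Frobenius and exchanging the variables replaces $j$ by $n-j$, so we may assume $n/2\le j<n$. For $b\in B'$, the element $b^{[j]}$ is a root of $G(W^{p^{n-j}},W)$. This polynomial is nonzero because $p^{n-j}>D$. Hence $|B'|\le Dp^{n-j}$, and so $s:=2j-n<n/3$.

Let $\tilde G$ be obtained from $G$ by raising the coefficients to the power $p^j$. Then $\tilde G(b^{[j]},b^{p^s})=0$ on $B'$. As $|B'|>D^2p^s$, B\'ezout's theorem gives $\tilde G(w,z^{p^s})=0$ on $C$. If $s>0$, differentiation yields $(\partial_1\tilde G)(w,z^{p^s})\,dw=0$. The first factor is nonzero, since $\tilde G$ is the irreducible equation of the pair $(w,z^{p^s})$ and $\partial_1\tilde G\ne0$. Also $dw\ne0$, since $\partial_ZG\ne0$. Hence $s=0$.
\end{proof}

For the last step we use Weil's bound in the following form (see \cite{Pe}); it is applied to shifted subfields in a similar way in \cite{MY}. Let $Y$ be a smooth, absolutely irreducible projective curve of genus $g$ over $\F_r$, and let $\chi$ be the quadratic character of $\F_r$. Let $f\in\F_r(Y)$ have $N$ distinct zeros and poles, and suppose that $f$ is not a square in $K(Y)$. Then
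\begin{equation}\label{eq:weil}
\Big|\sum_{\xi\in Y(\F_r),\ f(\xi)\ne0,\infty}\chi(f(\xi))\Big|\le(2g-2+N)\sqrt r.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:half}, $q=r^2$ and $G(b,\bar b)=0$ on $B'$. Fix $\omega\in\F_q\setminus\F_r$ and substitute $Z=U+\omega V$, $W=U+\bar\omega V$. In the coordinates $U,V$ the curve $C$ has more than $D^2$ points over $\F_r$. By B\'ezout's theorem it equals its Frobenius conjugate, so it is defined over $\F_r$. Equivalently, after scaling, $G$ has coefficients in $\F_q$ and $G(Z,W)=\bar G(W,Z)$.

For $a\in A$, the function $f_a:=(z-a)(w-\bar a)$ on $C$ is defined over $\F_r$. Its value at $(b,\bar b)$, for $b\in B'$, is the norm of $b-a$, which is a nonzero square in $\F_r$. Let $A_1$ be the set of those $a\in A$ for which $G(a,W)$ has a simple root $w_a\ne\bar a$. Set $L:=\lceil\frac14\log_2q\rceil$. We claim that $|A_1|<3L$.

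For $a\in A_1$, the function $f_a$ has a simple zero at the smooth point $(a,w_a)$, and at most one other $f_{a'}$ vanishes there. A directed graph with out-degrees at most one is $3$-colourable. So if $|A_1|\ge3L$, there are $L$ functions $f_a$ each of which has a simple zero at which the others do not vanish. No nonempty product of them is a square in $K(C)$. Expand $\prod_a\frac12(1+\chi(f_a))$ and sum over the rational points of the smooth model of $C$. The genus and the number of singular points of $C$ are at most $D^2$. By \eqref{eq:weil} and the Hasse--Weil bound,
\begin{equation*}
|B'|\le2^{-L}r+O\big((D^2+LD)\sqrt r\,\big)\le q^{1/4+o(1)},
\end{equation*}
which is false. This proves the claim.

If $\deg_WG\ge2$, then $G(a,W)$ has at least two simple roots for all but $O(D^2)$ values of $a$, because $G$ is irreducible and $\partial_WG\ne0$. This contradicts the claim. Hence $G=\alpha ZW+\beta Z+\bar\beta W+\gamma$, and irreducibility gives $\alpha\gamma\ne\beta\bar\beta$. So $B'$ lies on a circle. Every $a\in A$ outside this circle with $\alpha a+\bar\beta\ne0$ belongs to $A_1$. Thus at most $3L\le\log_2q$ elements of $A$ lie outside it.

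In particular the circle contains a large subset of $A$. As $a-b$ and $b-a$ have the same norm, we may exchange the roles of $A$ and $B$ in the claim. So at most $\log_2q$ elements of $B$ lie outside the same circle. This contradicts the choice of the sequence of counterexamples.
\end{proof}

\section{Application to the block-diagonal hierarchy}
\label{sec:sdp}

Let $G=(V,E)$ be a graph and $t\ge1$. Let $y$ be a real vector indexed by the subsets of $V$ of size at most $t+1$. For $|S|\le t-1$, let $Y_S$ be the matrix with entries $y_{S\cup I\cup J}$, where $I$ and $J$ range over the empty set and the singletons. By \cite[Lemma~2.2]{GLV}, the $t$-th level of the block-diagonal hierarchy gives the bound $\ell_t(G):=\max\sum_{i\in V}y_i$. Here the maximum is subject to $y_\emptyset=1$, $y_{ij}=0$ for $ij\in E$, and
\begin{equation}\label{eq:blocks}
\sum_{S\subseteq S'\subseteq T}(-1)^{|S'\setminus S|}Y_{S'}\succeq0\qquad(S\subseteq T\subseteq V,\ |T|=t-1).
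\end{equation}
It is at least as strong as $t-1$ rounds of the Lov\'asz--Schrijver operator applied to the theta body \cite[Section~3]{GLV}.

The next proposition is a routine use of the construction of Feige and Krauthgamer \cite{FK}. Bounds of this kind for Paley graphs have, as far as we recall, also been announced by Wang, Shen and Kobzar. We include a proof for completeness.

\begin{proposition}\label{prop:FK}
We have $\ell_t(P_q)\ge\sqrt q/(8t2^t)$.
\end{proposition}

\begin{proof}
Set $\mu:=1/(8t2^t\sqrt q)$. Let $y_I:=\mu^{|I|}2^{\binom{|I|}2}$ if $I$ is stable, and $y_I:=0$ otherwise. The objective value is $q\mu$, so it remains to check \eqref{eq:blocks}. We may assume that $S$ is stable. The rows indexed by $S$ repeat the row indexed by $\emptyset$, and those indexed by $T\setminus S$ vanish. So we delete the rows and columns indexed by $T$.

Let $\Sigma$ be the matrix with zero diagonal and with entries $-1$ on edges and $+1$ on non-edges. It has norm $\sqrt q$. For a stable set $S'\subseteq T$, set $\mu_{S'}:=2^{|S'|}\mu\le1/(16t\sqrt q)$. Let $x_{S'}$ be the restriction of $x$ to the vertices outside $T$ with no neighbour in $S'$. The quadratic form of $Y_{S'}$ at $(x_0,x)$ is
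\begin{equation*}
y_{S'}\Big[(x_0+\mu_{S'}\mathbf 1^Tx_{S'})^2+\mu_{S'}(1-\mu_{S'})\|x_{S'}\|^2+\mu_{S'}^2x_{S'}^T\Sigma x_{S'}\Big].
\end{equation*}
Set $\lambda:=x_0+\mu_S\mathbf 1^Tx_S$. For $S'=S$ the bracket is at least $\lambda^2+\mu_S\|x_S\|^2/2$. For $S'\supsetneq S$, the linear form in the bracket differs from $\lambda$ by at most $\|x_S\|/16t$, so the bracket lies between $0$ and $2\lambda^2+\|x_S\|^2/8t$. Moreover $\sum_{S'\supsetneq S}y_{S'}\le2t\mu_Sy_S$. Hence the form in \eqref{eq:blocks} is at least
\begin{equation*}
y_S\big[(1-4t\mu_S)\lambda^2+\mu_S\|x_S\|^2/4\big]\ge0.\qedhere
\end{equation*}
\end{proof}

Combining this with Corollary~\ref{cor:clique} gives the following.

\begin{corollary}
Let $q=p^n\equiv1\pmod4$, and let $n\to\infty$ through odd values. Then, uniformly in $p$ and $t$,
\begin{equation*}
\frac{\ell_t(P_q)}{\alpha(P_q)}\ge\frac{q^{1/6-o(1)}}{t\,2^t}.
\end{equation*}
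In particular, the hierarchy needs at least $(\frac16-o(1))\log_2q$ levels to approximate $\alpha(P_q)$ within a factor $q^{o(1)}$.
\end{corollary}

For even $n$, in contrast, the first level is already exact.

\section{Examples}
\label{sec:ex}

We close with two examples which show the limits of Theorem~\ref{thm:main}; no priority is claimed for them. The first, taken with $r$ a nonsquare, shows that the exponent $1/3$ cannot be lowered in any odd characteristic.

\begin{example}
\upshape
Let $q=r^3$ with $r\ge5$ odd. Choose $\theta\in\F_q\setminus\F_r$ and set $\theta_i:=\theta^{r^i}$ for $i=0,1,2$. Let $\sigma_i$ be the M\"obius involution which exchanges $\infty$ with $\theta_i$ and also exchanges the other two conjugates. Thus
\begin{equation*}
\sigma_0(x)=\theta_0+\frac{(\theta_1-\theta_0)(\theta_2-\theta_0)}{x-\theta_0},\qquad\sigma_0\sigma_1=\sigma_2.
\end{equation*}
Every $\tau\in\sigma_1(\F_r)$ satisfies $\tau^r=\sigma_0(\tau)$. So $T:=\sigma_1(\F_r)\setminus\F_r$ has at least $r-2$ elements. Set $\phi(x):=x+\sigma_0(x)$. For $v\in\F_r$ and $\tau\in T$ we have
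\begin{equation*}
\phi(v)-\phi(\tau)=\frac{(v-\tau)(v-\sigma_0(\tau))}{v-\theta_0}=\frac{(v-\tau)^{r+1}}{v-\theta_0},
\end{equation*}
and the numerator is a nonzero square. Choose $c\ne0$ such that $c(v-\theta_0)$ is a square for all $v$ in a set $U\subseteq\F_r$ with $|U|\ge r/2$. Since $\phi$ has degree $2$, the sets $A:=c\,\phi(T)$ and $B:=c\,\phi(U)$ form a biclique with $|A|,|B|\ge q^{1/3}/4$.
\end{example}

The second example shows that the number of exceptional points has the right order.

\begin{example}
\upshape
Let $q=r^2$, and choose $L=\lfloor\frac1{12}\log_2q\rfloor$ pairwise non-conjugate elements $c_1,\ldots,c_L$ of $\F_q\setminus\F_r$. Let $A$ be the set of those $a\in\F_r$ for which every $c_i-a$ is a square. By \eqref{eq:weil}, $|A|=2^{-L}r+O(L\sqrt r)=q^{5/12+o(1)}$. Then $A$ and $B:=(\F_r\setminus A)\cup\{c_1,\ldots,c_L\}$ form a biclique, and $L$ points of $B$ lie outside the circle $\F_r$.
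\end{example}

\end{document}
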